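\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem 3.2}
\newtheorem*{thmB}{Theorem 5.1}
\def\R{\mathbb{R}}
\def\G{\mathbb{G}}
\def\Sp{\mathbb{S}}
\def\N{\mathsf{N}}
\def\W{\mathcal{W}}
\def\V{\mathcal{V}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\P{\mathcal{P}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\supp}{supp}

\title{On Wolff potentials for sub-Laplacians and singular Yamabe problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the compact sets that a potential for the sub-Laplacian can place at infinite distance. In every homogeneous Carnot group of homogeneous dimension $Q>2$, they are the null sets of a nonlinear capacity of critical dimension $\frac{Q-2}2$. This sharpens the Hausdorff dimension estimate of Ma and Qing and removes their polarizability assumption. We then solve the positive singular Yamabe problem on the round, CR, quaternionic and octonionic spheres: the complement of a closed set with at least two points carries a complete conformal structure of constant positive scalar curvature if and only if the set has capacity zero.
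\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine exactly which compact sets can be sent to infinity by a potential for a sub-Laplacian, and to solve the corresponding singular Yamabe problems. Let $\G$ be a homogeneous Carnot group of homogeneous dimension $Q>2$. Let $\Gamma$ be the fundamental solution for its sub-Laplacian and let $B(x,r)$ denote Carnot--Carath\'eodory balls. Throughout,
$$
s=\frac{Q-2}2,\qquad p=\frac{Q+2}{Q-2}=1+\frac2s .
$$
The potential of a finite nonnegative measure $\mu$ is $G\mu(x)=\int\Gamma(y^{-1}\circ x)\,d\mu(y)$.

Ma and Qing \cite[Theorem 3.4]{MQ} proved that $\dim_{\mathcal H}S\le s$ if $\G$ is polarizable and $(G\mu)^{1/s}$ has infinite integral along horizontal curves issuing from the compact set $S$. Their second proof \cite{MQ2} also needs polarizability, since both use the polar coordinates of \cite{BT}. We replace this estimate by a necessary and sufficient condition that holds in all Carnot groups. It is expressed by the Wolff potential and its capacity,
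\begin{gather}
\W\mu(x)=\int_0^\infty\mu(B(x,r))^{1/s}\,\frac{dr}{r^2},\label{wolff}\\
\Capa(S)=\sup\{\nu(S):\ \supp\nu\subset S,\ \W\nu\le1\text{ on }\supp\nu\}.\label{cap}
\end{gather}
In $\R^n$ this capacity has the same null sets as the Bessel capacity $C_{1+2/n,\,n/2}$ (cf. \cite{HW}).

\begin{thmA}
For a compact subset $S$ of any homogeneous Carnot group with $Q>2$, the following are equivalent.
\begin{itemize}
\item[(i)] There is a finite measure $\mu$ such that $\int_0^1(G\mu(\gamma(t)))^{1/s}dt=\infty$ for every horizontal curve $\gamma\in C[0,1]\cap C^1(0,1]$ of bounded speed with $\gamma(0)\in S$.
\item[(ii)] $\Capa(S)=0$.
\item[(iii)] There is a finite measure $\mu$ supported in $S$ with $\W\mu=\infty$ at every point of $S$.
\end{itemize}
\end{thmA}

Capacity zero implies $\dim_{\mathcal H}S\le s$, and it is implied by $\mathcal H^s(S)<\infty$ (Corollary \ref{Cor:hausdorff}). In Theorem \ref{Thm:super} we derive it for complete supersolutions in any Carnot group.

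For the geometric applications, let $\Sp$ be the round sphere $\Sp^n$ with $n\ge3$, or the standard CR, quaternionic contact or octonionic contact sphere. The Cayley transform identifies $\Sp$ with $\N\cup\{\infty\}$, where $\N$ is $\R^n$ or the Iwasawa nilpotent group of $SU(n+1,1)$, $Sp(n+1,1)$ or $F_{4(-20)}$. A \emph{conformal structure} means a metric or contact form $\theta=u^{\frac4{Q-2}}\theta_0$ conformal to the standard one, and $R_\theta$ is its scalar curvature. We regard a proper closed subset of $\Sp$ as a compact subset of $\N$ by putting the pole outside it.

\begin{thmB}
For a proper closed subset $S\subset\Sp$ with at least two points, the following are equivalent.
\begin{itemize}
\item[(a)] $\Capa(S)=0$.
\item[(b)] $\Sp\setminus S$ carries a complete conformal structure of constant positive scalar curvature.
\item[(c)] $\Sp\setminus S$ carries a complete conformal structure of zero scalar curvature.
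\item[(d)] For some neighborhood $\Omega$ of $S$, the set $\Omega\setminus S$ carries a conformal structure $\theta$ that is complete near $S$ and has $R_\theta^-\in L^{\frac{2Q}{Q+2}}(dv_\theta)$.
\end{itemize}
\end{thmB}

The implication (d)$\Rightarrow$(a) sharpens \cite[Theorems 4.2 and 4.3]{MQ}, and it drops the assumption made there that $R_\theta^-\in L^q$ for some $q>Q/2$. Dimension estimates of this kind go back to Schoen and Yau \cite{SY}, and to Chanillo and Yang \cite{CY} in CR geometry. On the round sphere, (a)$\Leftrightarrow$(c) is due to Karakhanyan \cite{Ka}, who related completeness to the Wolff potential; see also Deng \cite{De} for the construction of the measure in (iii).

The main new implication is (a)$\Rightarrow$(b). On the round sphere, (b) was obtained by Schoen \cite{Sc} for finite sets (see also \cite{MP}), and by Pacard \cite{Pa} for submanifolds of dimension $\frac{n-2}2$. Recently Li and Zhang \cite{LZ} obtained it for all closed sets with at least two points and $\dim_{\mathcal H}S<\frac{n-2}2$, leaving the critical dimension open. Theorem \ref{Thm:main} settles that case. On CR spheres, (b) was known for special sets such as two points \cite{Af} and certain subspheres \cite{GMM}; see also \cite{CT}. To our knowledge it is new for general finite sets in the three non-Riemannian geometries.

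Our solutions are perturbations of infinite sums of bubbles arranged in towers, as in \cite{Sc,Af}. The towers are added in generations, each of which has little mass and contributes a fixed length. This scheme, and the control of interactions by inequalities of Kalton--Verbitsky type \cite{KV}, appear in \cite{LZ}. To reach all sets of capacity zero, we choose each generation from an equilibrium measure for the Wolff potential. To avoid ODE methods and the linear theory of Delaunay ends, we balance the towers by a variational inequality and a Pohozaev identity.

A single point has capacity zero, but (b) fails for it on the round and CR spheres by the classification theorems of \cite{CGS} and \cite{Li}. So the answer is complete in these two geometries. We do not decide (b) for a single point in the other two, and we do not treat curved backgrounds.

Section \ref{Sect:wolff} contains the tools from potential theory. In Section \ref{Sect:polar} we prove Theorem \ref{Thm:potential} and its version for supersolutions. In Section \ref{Sect:bubbles} we study sums of bubbles, and in Section \ref{Sect:geo} we prove Theorem \ref{Thm:main}.

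\section{On Wolff potentials in homogeneous Carnot groups}\label{Sect:wolff}

\subsection{Basic notations and definitions}
Our reference for $\G=(\R^N,\circ,\delta_\lambda)$ is \cite{BLU}. We write $Z_j$ for the Jacobian generators, $\nabla$ for the horizontal gradient, $\Delta=\sum Z_j^2$, $d$ for the Carnot--Carath\'eodory distance, and $|x|=d(0,x)$. Lebesgue measure is left and right invariant, and $|B(x,r)|=cr^Q$. The kernel $\Gamma(x,y)=\Gamma(y^{-1}\circ x)$ is symmetric, homogeneous, and smooth off the diagonal, with $\Gamma(x,y)\asymp d(x,y)^{-2s}$. By \cite{Fo}, functions that are bounded above and away from zero and solve $-\Delta u=\kappa u^p+(\text{smooth})$ are smooth, with interior estimates.

Measures are finite and nonnegative, and we write $Gf=G(f\,dx)$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on the group. Summing over dyadic annuli gives
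\begin{equation}\label{elem}
G\one_{B(y,r)}(x)\le Cr^Q\max\{r,d(x,y)\}^{-2s},\qquad G\big(|\cdot|^{-4}\one_{\{|\cdot|>r\}}\big)\le Cr^{-2}.
\end{equation}

For $r>0$ and $\rho\ge0$ we set
\begin{gather*}
G_r\mu(x)=\int\max\{r,d(x,y)\}^{-2s}d\mu(y)=2s\int_r^\infty\mu(B(x,t))\,t^{-2s-1}dt,\\
\V_\rho\mu(x)=\int_\rho^\infty(G_r\mu(x))^{1/s}dr .
\end{gather*}
As $r$ increases, $G_r\mu$ decreases and $r^{2s}G_r\mu$ increases. The latter fact and the triangle inequality give, respectively,
\begin{equation}\label{trunc}
r\,(G_r\mu(x))^{1/s}\le\V_r\mu(x),\qquad G_r\mu(x)\le4^sG_r\mu(y)\ \text{ if }d(x,y)\le r .
\end{equation}

\begin{lemma}\label{Lem:equiv}
$\W\mu\le\V_0\mu\le C\,\W\mu$.
\end{lemma}

\begin{proof}
The first inequality follows from $G_r\mu(x)\ge r^{-2s}\mu(B(x,r))$. For the second, put $a_j=(2^jr)^{-2s}\mu(B(x,2^{j+1}r))$. Then $G_r\mu(x)\le C\sum_{j\ge0}a_j\le C\sup_j2^{js/2}a_j$, so $(G_r\mu(x))^{1/s}\le C\sum_j2^{j/2}a_j^{1/s}$. It remains to note that $\int_0^\infty a_j^{1/s}dr=2^{1-j}\W\mu(x)$.
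\end{proof}

\subsection{Discrete equilibrium measures}

\begin{lemma}\label{Lem:equil}
Let $K$ be compact and nonempty, and let $\rho>0$. There is a measure $\mu_\rho$, carried by finitely many points of $K$ at mutual distances at least $\rho$, such that
$$
\V_\rho\mu_\rho=1\ \text{ on }\supp\mu_\rho,\qquad \V_\rho\mu_\rho\ge\tfrac14\ \text{ on }K.
$$
If $\Capa(K)=0$, then $\mu_\rho(K)\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Let $\{x_a\}$ be a maximal $\rho$-separated subset of $K$. Given $m_a\in[0,2\rho^s]$, let $\mu$ have mass $m_a$ at $x_a$. Replace each $m_a$ by the point of $[0,2\rho^s]$ nearest to $m_a+1-\V_\rho\mu(x_a)$. This continuous map of a cube has a fixed point by Brouwer's theorem. At the fixed point $m_a=2\rho^s$ is impossible, because then $\V_\rho\mu(x_a)\ge m_a^{1/s}/\rho>1$. Hence $\V_\rho\mu(x_a)\ge1$ for all $a$, with equality when $m_a>0$. The lower bound on $K$ follows from \eqref{trunc}.

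We have $\mu_\rho(K)^{1/s}\le\max\{\rho,\operatorname{diam}K\}$, so the masses stay bounded. Let $\nu$ be a weak limit along a sequence $\rho\to0$. Each $y\in\supp\nu$ is a limit of points $y_\rho\in\supp\mu_\rho$, and $G_r\mu_\rho(y_\rho)\to G_r\nu(y)$ for every $r>0$. By Fatou's lemma, $\W\nu(y)\le\V_0\nu(y)\le1$. Thus $\nu=0$ if $\Capa(K)=0$.
\end{proof}

\subsection{Integral inequalities about potentials}
The following inequalities are of the type studied in \cite{HW,KV}.

\begin{lemma}\label{Lem:ineq}
\textup{(a)} If $V\ge0$, then $G(V\,G\mu)\le C\,\|GV\|_\infty\,G\mu$.

\textup{(b)} If $\rho>0$ and $\V_\rho\mu\le\epsilon$ on $\supp\mu$, then $G\big((G_\rho\mu)^p\big)\le C\epsilon^2\,G_\rho\mu$.
\end{lemma}

\begin{proof}
One of $d(x,z)$ and $d(z,y)$ is at least $d(x,y)/2$. Hence
$$
\Gamma(x,z)\Gamma(z,y)\le C\,\Gamma(x,y)\big(\Gamma(x,z)+\Gamma(z,y)\big),
$$
and (a) follows by integration. For (b), we differentiate $(G_r\mu(x))^p$ in $r$ and use \eqref{trunc}:
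\begin{align*}
(G_\rho\mu(x))^p&=2sp\int_\rho^\infty(G_r\mu(x))^{2/s}\mu(B(x,r))\,r^{-2s-1}dr\\
&\le C\int\!\!\int_\rho^\infty(G_r\mu(y))^{2/s}\,\one_{B(y,r)}(x)\,r^{-2s-1}dr\,d\mu(y).
\end{align*}
Apply $G$ and \eqref{elem}. Since $Q=2s+2$, it suffices to have $\int_\rho^\infty r(G_r\mu(y))^{2/s}dr\le\epsilon^2$ on $\supp\mu$. This holds by \eqref{trunc}.
\end{proof}

\section{On the size of polar sets of potentials for sub-Laplacians}\label{Sect:polar}

\subsection{Horizontal curves of finite length}
Horizontal curves are locally absolutely continuous, and $\int_\gamma$ denotes integration with respect to arclength. In place of polar coordinates we use random chains of curves. The averaging step is the one in Varopoulos's proof of the Poincar\'e inequality \cite{Va}.

\begin{proposition}\label{Prop:curves}
Let $\mu$ be a measure and $x\in\G$.
\begin{itemize}
\item[(a)] If $\W\mu(x)=\infty$, then $\int_\gamma(G\mu)^{1/s}=\infty$ for every nonconstant horizontal curve $\gamma$ whose closure contains $x$.
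\item[(b)] If $\W\mu(x)<\infty$ and $E$ is a Lebesgue null set, there is a horizontal curve $\gamma\in C[0,1]\cap C^1(0,1]$ of bounded speed such that $\gamma(0)=x$, $\gamma(t)\notin E$ for almost all $t$, and $\int_0^1(G\mu(\gamma(t)))^{1/s}dt<\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) If $d(x,y)=r$, then $G\mu(y)\ge c\,G_r\mu(x)$. The $1$-Lipschitz function $d(x,\cdot)$ takes all values of some interval $(0,r_1)$ along $\gamma$. So the integral is at least $c\int_0^{r_1}(G_r\mu(x))^{1/s}dr=\infty$.

(b) Let $q=\max\{1,1/s\}<\frac Q{Q-2}$. The $L^q$ mean of $\Gamma(\cdot,z)$ over $B(x,r)$ is at most $C\max\{r,d(x,z)\}^{-2s}$. The inequalities of Minkowski and Jensen therefore give
\begin{equation}\label{mean}
r^{-Q}\int_{B(x,r)}(G\mu)^{1/s}\le C(G_r\mu(x))^{1/s}.
\end{equation}

By \cite[Lemma 1.40]{FS}, every $h\in\G$ is a product of a fixed number of exponentials of horizontal vectors of length at most $C|h|$. The lexicographically least such choice is a Borel function of $h$. We run through the corresponding segments, coming smoothly to rest at each corner. This gives horizontal $C^1$ curves $\gamma_h:[0,1]\to\G$ from $0$ to $h$, with speed at most $C|h|$ and zero velocity at both ends.

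Choose independent points $y_k$, $k\ge0$, uniformly distributed in $B(x,2^{-k})$. For $2^{-k-1}\le t\le2^{-k}$ put
$$
\gamma(t)=y_{k+1}\circ\gamma_h(2^{k+1}t-1),\qquad h=y_{k+1}^{-1}\circ y_k ,
$$
and let $\gamma(0)=x$. This curve has the required regularity. For such $t$ and Borel $f\ge0$, the left and then the right invariance of Lebesgue measure give
$$
\mathbb E f(\gamma(t))\le C2^{2kQ}\int_{|h|<2^{1-k}}\int_{B(x,2^{-k})}f\big(y\circ\gamma_h(2^{k+1}t-1)\big)\,dy\,dh\le C2^{kQ}\int_{B(x,C2^{-k})}f .
$$
By \eqref{mean}, $\mathbb E\int_0^1(G\mu(\gamma(t)))^{1/s}dt\le C\sum_k2^{-k}(G_{2^{-k}}\mu(x))^{1/s}\le C\,\V_0\mu(x)<\infty$. We may assume that $E$ is Borel. Taking $f=\one_E$, we see that almost every $\gamma$ has all the stated properties.
\end{proof}

\subsection{The capacity criterion}

\begin{theorem}\label{Thm:potential}
For a compact set $S\subset\G$, the conditions \textup{(i)}, \textup{(ii)} and \textup{(iii)} of the introduction are equivalent. A given measure $\mu$ has the property in \textup{(i)} if and only if $\W\mu=\infty$ on $S$.
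\end{theorem}

\begin{proof}
The last assertion follows from Proposition \ref{Prop:curves}; for constant curves, note that $\W\mu(x)=\infty$ forces $G\mu(x)=\infty$. In particular (iii) implies (i).

Assume (i), so that $\W\mu=\infty$ on $S$. Let $\nu$ be as in \eqref{cap} and let $t>0$. Each $x\in\supp\nu$ has a radius $r$ with $\mu(B(x,r))>t\,\nu(B(x,3r))$, for otherwise $\W\mu(x)\le3t^{1/s}\W\nu(x)<\infty$. Finitely many of these balls cover $\supp\nu$, and Vitali's lemma gives $\nu(S)\le\mu(\G)/t$. Letting $t\to\infty$ proves (ii).

Assume (ii). By Lemma \ref{Lem:equil} there are $\rho_j$ with $\mu_{\rho_j}(S)\le2^{-j}$. The measure $\mu=\sum_jj^s\mu_{\rho_j}$ is finite, and $\V_0\mu\ge j/4$ on $S$ for every $j$. This proves (iii).
\end{proof}

\begin{corollary}\label{Cor:hausdorff}
If $\Capa(S)=0$, then $\mathcal H^h(S)=0$ for every increasing gauge $h$ with $\int_0^1h(r)^{1/s}r^{-2}dr<\infty$. In particular $\dim_{\mathcal H}S\le s$. Conversely, $\mathcal H^s(S)<\infty$ implies $\Capa(S)=0$.
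\end{corollary}

\begin{proof}
Take $\mu$ as in (iii). Then $\limsup_{r\to0}\mu(B(x,r))/h(10r)=\infty$ for all $x\in S$, and the $5r$-covering lemma gives $\mathcal H^h(S)=0$.

Conversely, let $\nu$ be as in \eqref{cap}. The convergence of \eqref{wolff} gives $\nu(B(x,r))=o(r^s)$ at each $x\in\supp\nu$. The set of $x\in\supp\nu$ with $\nu(B(x,r))\le\kappa r^s$ for all $r<1/j$ has $\nu$-measure at most $C\kappa\,\mathcal H^s(S)$. Let $j\to\infty$ and then $\kappa\to0$.
\end{proof}

\subsection{On complete supersolutions}
Let $S$ be a compact subset of a bounded open set $\Omega\subset\G$. A positive function $u\in C^\infty(\Omega\setminus S)$ is \emph{complete near $S$} if $\int_\gamma u^{1/s}=\infty$ for every horizontal curve in $\Omega\setminus S$ that accumulates at a point of $S$.

\begin{theorem}\label{Thm:super}
Suppose that $u$ is complete near $S$ and that $\Delta u\le f$ in $\Omega\setminus S$, where $0\le f\in L^1(\Omega\setminus S)$. Then $\Capa(S)=0$.
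\end{theorem}

\begin{proof}
Adding the bounded components of $\G\setminus S$ to both $S$ and $\Omega$, we may assume that $\G\setminus S$ is connected. After shrinking $\Omega$, we may extend $u$ to a smooth positive function on $\G\setminus S$ that equals $1$ near infinity. We extend $f$ by zero.

The length space given by $\int_\gamma u^{1/s}$ on $\G\setminus S$ is complete and locally compact. By the Hopf--Rinow theorem, the distance $\varrho$ from a base point is proper. So $\zeta_j=\min\{1,(j+1-\varrho)^+\}$ vanishes near $S$ and increases to $1$ off $S$. Also $|\nabla\zeta_j|\le u^{1/s}\one_{\{j<\varrho<j+1\}}$ almost everywhere. Since $\Omega$ has finite volume, for each $k$ we have
\begin{equation}\label{cutoff}
\int_{\Omega\cap\{u\le k+1\}}|\nabla\zeta_j|^2\to0\quad\text{as }j\to\infty .
\end{equation}

Fix a smooth convex function $H$ with $H(t)=-t$ for $t\le-1$ and $H(t)=0$ for $t\ge1$. Put $w=H(u-k)$ off $S$ and $w=0$ on $S$. Then $w$ is bounded, it vanishes where $u\ge k+1$, and $\Delta w\ge-f$ in $\Omega\setminus S$. Testing with $w\zeta_j^2\varphi^2$ for $\varphi\in C_c^\infty(\Omega)$ and using \eqref{cutoff}, we find $\varphi\nabla w\in L^2(\Omega\setminus S)$. For $\varphi\ge0$,
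$$
\int w\zeta_j\Delta\varphi=\int\zeta_j\varphi\,\Delta w+\int(\varphi\nabla w-w\nabla\varphi)\cdot\nabla\zeta_j\ge-\int f\varphi-o(1)
$$
by \eqref{cutoff} again. Thus $u_k=k-w$ satisfies $\mu_k:=f-\Delta u_k\ge0$ in $\mathcal D'(\Omega)$. The functions $u_k$ increase to $u$ off $S$, and they equal $k$ on $S$.

Take $0\le\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near $S$. For large $k$ we have $u_k=u$ near $\supp\nabla\chi$. Hence $\int\chi\,d\mu_k=\int(f\chi-u\Delta\chi)$ is bounded, and
$$
\chi u_k=G\big(\chi\mu_k-\chi f-2\nabla\chi\cdot\nabla u-u\Delta\chi\big)\le G(\chi\mu_k)+C_1
$$
with $C_1$ independent of $k$. Let $\mu$ be a weak limit of $\chi\mu_k$. By monotonicity, $\chi u_k\le G\mu+C_1$ almost everywhere for every $k$. Therefore $|S|=0$, and $u\le G\mu+C_1$ almost everywhere near $S$.

Suppose that $\W\mu(x)<\infty$ for some $x\in S$. Proposition \ref{Prop:curves}(b) gives a curve with $\gamma(0)=x$ and a small $t_0>0$ such that $\gamma(t_0)\notin S$ and $\int_0^{t_0}u(\gamma(t))^{1/s}dt<\infty$. Following it backwards from $t_0$ until it first meets $S$ contradicts completeness. So $\W\mu=\infty$ on $S$, and Theorem \ref{Thm:potential} applies.
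\end{proof}

\section{On sums of bubbles in Iwasawa groups}\label{Sect:bubbles}

From now on the group is $\N$, of topological dimension $N$.

\subsection{Bubbles and Cayley transforms}\label{Sub:cayley}
We recall some facts from \cite{FL,CLZ1,CLZ2}; they are classical for $\R^n$. In the usual coordinates $(z,t)$, with $t$ absent for $\R^n$, $\Gamma$ is a multiple of $(|z|^4+|t|^2)^{-s/2}$. A multiple $U$ of $((1+|z|^2)^2+|t|^2)^{-s/2}$ satisfies $U=G(U^p)$. Thus $U\asymp(1+|x|)^{-2s}$, and $U/\Gamma\to M:=\int U^p$ at infinity.

The Cayley transform $\psi:\N\cup\{\infty\}\to\Sp\subset\R\times\R^N$ has $\psi(0)=e_0=(1,0)$ and $\psi(\infty)=-e_0$. It carries $d\sigma=U^{p+1}dx$ to a multiple of the round measure. It carries
$$
Tf=U^{-1}G(U^pf)
$$
to the inverse of the conformal sub-Laplacian, normalized by $T1=1$. On the round sphere, $T^{-1}$ has the eigenvalue $\frac{(j+s)(j+s+1)}{s(s+1)}$ on harmonics of degree $j$. On the other spheres its eigenvalue on the bispherical harmonics of type $(j,k)$ is
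$$
\frac{(j+\frac s2)(k+\frac s2-\iota)}{\frac s2(\frac s2-\iota)} .
$$
Here $\iota=0$ and $j,k\ge0$ in the CR case, while $\iota=1$ or $3$ and $j\ge k\ge0$ in the quaternionic and octonionic cases. In all cases the eigenvalue equals $p$ exactly in degree one. So \emph{the kernel of $1-pT$ is spanned by the components of $\psi$.}

With respect to $\sigma$, the operator $T$ has the symmetric kernel $\Gamma(x,y)/(U(x)U(y))$. This kernel is continuous off the diagonal of $\Sp$ and invariant under a transitive group of rotations. At $x=0$ it is comparable to $1+|y|^{-2s}$, so it is uniformly in $L^q(\sigma)$ in each variable, where we fix $q=\frac Q{Q-1}$. Hence $T$ is compact on $L^1(\sigma)$, and it maps $L^1\to L^q$ and $L^Q\to L^\infty$. By interpolation, a fixed power of $T$ maps $L^1\to L^\infty$.

Fix $\beta\in C_c^\infty(B(0,1);\R^{N+1})$ such that $\int\beta\otimes\psi\,d\sigma$ is the identity matrix. By the Fredholm alternative, for each $h\in L^1(\sigma)$ there is a unique $\phi=\mathcal Ah$ with
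\begin{equation}\label{fred}
\phi-pT\phi=T(h+c\cdot\beta),\qquad c=-\int h\psi\,d\sigma,\qquad\int\phi\psi\,d\sigma=0 .
\end{equation}
It satisfies $\|\mathcal Ah\|_{1}\le C\|h\|_{1}$ and $\|\mathcal Ah\|_\infty\le C\|h\|_{Q}$.

The \emph{bubble} with center $\xi_i$ and scale $\lambda_i$ is $U_i=\lambda_i^{-s}U\circ\pi_i$, where $\pi_i(x)=\delta_{1/\lambda_i}(\xi_i^{-1}\circ x)$. It satisfies $U_i=G(U_i^p)$ and $\int U_i^p=M\lambda_i^s$. We write $\psi_i,\beta_i,\sigma_i,T_i,\mathcal A_i$ for the objects pulled back by $\pi_i$; thus $d\sigma_i=U_i^{p+1}dx$. The interactions of two bubbles are
$$
F_{ij}=\int U_j^pU_i\,dx=F_{ji},\qquad\Phi_{ij}=\int U_j^pU_i\psi_i\,dx,\qquad|\Phi_{ij}|\le F_{ij}.
$$
For $\omega\in\R^N$ with $|\omega|\le\frac1{10}$, let $y(\omega)=\psi^{-1}(\sqrt{1-|\omega|^2},\omega)$. Fix $C_0$ with $|y(\omega)|+1\le C_0$ for all such $\omega$.

\begin{lemma}\label{Lem:two}
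Let $d(x_0,\xi_i)\le C_0\lambda_i$ and $D=\lambda_j+d(x_0,\xi_j)$. Then $F_{ij}\le C\lambda_i^sU_j(x_0)$. As $\lambda_i/D\to0$,
$$
\Phi_{ij}=M\lambda_i^sU_j(x_0)\,(-e_0+o(1)).
$$
\end{lemma}

\begin{proof}
We have $U_i\le C\lambda_i^s\Gamma(\cdot,x_0)$ and $\int U_j^p\,\Gamma(\cdot,x_0)=U_j(x_0)$, which gives the first claim. Let $L=(D/\lambda_i)^{1/2}$. Outside $B(x_0,L\lambda_i)$ we have $U_i\psi_i=M\lambda_i^s\Gamma(\cdot,x_0)(-e_0+o(1))$. Inside this ball $U_j^p\le CD^{-2}U_j(x_0)$, so the ball contributes at most $CL^{-2}U_j(x_0)$ to $\int U_j^p\,\Gamma(\cdot,x_0)$.
\end{proof}

\subsection{The reduction for infinite families}
A \emph{family} $\B$ is a countable collection of bubbles of finite \emph{mass} $\sum\lambda_i^s$. For a subfamily $J$ let $W_J=\sum_JU_j$ and $\Sigma_J=\sum_JU_j^p$, so that $W_J=G\Sigma_J$. We omit $J$ for the whole family, and we put $F_i=\sum_{j\ne i}F_{ij}$.

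\begin{definition}
A family is \emph{$\eta$-sparse} if $G(W_J^p)\le(1+\eta)W_J$ for every subfamily $J$. It is \emph{$\eta$-admissible} if, in addition, $F_i\le\eta$ for all $i$.
\end{definition}

Integrating the sparseness inequality against $U_i^p$, for any bubble $U_i$, gives $\int W_J^pU_i\le(1+\eta)\int\Sigma_JU_i$. Letting $\lambda_i\to\infty$, we obtain
\begin{equation}\label{Lp}
\int W_J^p\le(1+\eta)M\sum_J\lambda_j^s .
\end{equation}

The next proposition is a Lyapunov--Schmidt reduction whose constants do not depend on the family.

\begin{proposition}\label{Prop:red}
For small $\eta$, every $\eta$-admissible family determines a function $u=W(1+f)$ with $\|f\|_\infty\le C\eta$, and vectors $c_i\in\R^{N+1}$ with $|c_i|\le C\eta$, such that
\begin{equation}\label{red}
u=G\Big(u^p+\sum_i(c_i\cdot\beta_i)U_i^p\Big).
\end{equation}
Moreover, uniformly as $\eta\to0$,
\begin{equation}\label{force}
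\Big|c_i+\sum_{j\ne i}\Phi_{ij}\Big|\le o(1)F_i .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: existence.} Write $u^p=\Sigma+p\Sigma f+\mathcal R(f)$, where
$$
\mathcal R(f)=(W^p-\Sigma)(1+f)^p+\Sigma\big((1+f)^p-1-pf\big).
$$
Then \eqref{red} reads $Wf=\sum_iU_iT_i(pf+c_i\cdot\beta_i)+G\mathcal R(f)$. By \eqref{fred}, it holds with $c_i=-p\int f\psi_i\,d\sigma_i$ provided that
\begin{equation}\label{system}
\phi_i=p\,\mathcal A_i(f-\phi_i),\qquad g=\frac{G\mathcal R(f)}W,\qquad\text{where }f=g+\sum_j\frac{U_j}W\phi_j .
\end{equation}
We treat \eqref{system} as a fixed point problem for $(\phi,g)$, with $\|\phi\|=\sup_i\|\phi_i\|_\infty$. We have
\begin{equation}\label{fphi}
|f-\phi_i|\le|g|+2\|\phi\|\Big(1-\frac{U_i}W\Big),\qquad\int\Big(1-\frac{U_i}W\Big)d\sigma_i\le F_i .
\end{equation}
Since $0\le1-U_i/W\le1$, the first component of the map, which is linear, is bounded by $C_1\|g\|_\infty+C\eta^{1/Q}\|\phi\|$.

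Sparseness gives $G(W^p-\Sigma)\le\eta W$. So the second component is at most $\eta$ at the origin, and it is $C\eta$-Lipschitz in $f$ while $\|f\|_\infty=O(\eta)$. In the norm $\max\{\|\phi\|/(4C_1),\|g\|_\infty\}$, the map is therefore a $\frac12$-contraction of the ball of radius $2\eta$. Its fixed point defines $u$ and the $c_i$.

\emph{Step 2: an $L^1$ estimate.} Fix $i$ and take all norms with respect to $\sigma_i$. Let $J$ consist of the other bubbles, and let $h=W_J/U_i=T_i(\Sigma_J/U_i^p)$. The mapping properties of $T$ and the sparseness of $J$ give
\begin{equation}\label{hbounds}
\|h\|_1=F_i,\qquad\|h\|_q\le CF_i,\qquad\|h\|_p^p=\int W_J^pU_i\le(1+\eta)F_i .
\end{equation}
Also $|\mathcal R(f)|\le C(W^p-U_i^p)+CU_i^pf^2\le CU_i^p(h+h^p+\eta|f|)$. Hence
$$
\|g\|_1\le\int U_i^p\,G|\mathcal R(f)|=\int U_i|\mathcal R(f)|\le CF_i+C\eta\|f\|_1 .
$$
By \eqref{system} and \eqref{fphi}, $\|f\|_1\le C\|f-\phi_i\|_1\le C\|g\|_1+CF_i$. Thus $\|f\|_1\le CF_i$.

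\emph{Step 3: proof of \eqref{force}.} Write $u=U_i(1+v)$, so that $v=h+(1+h)f$. Put $\mathcal N(v)=(1+v)^p-1-pv$. We integrate \eqref{red} against $pU_i^p\psi_i$, whose potential is $U_i\psi_i$. Since $\int\psi\,d\sigma=0$ and $|c_j|\le C\eta$, we get
$$
c_i=-\int\mathcal N(v)\psi_i\,d\sigma_i+O(\eta F_i).
$$
For small $\kappa>0$,
$$
|\mathcal N(v)-h^p|\le\begin{cases}
C(\kappa+\kappa^{p-1}+\eta)(h+|f|)&\text{if }h\le\kappa,\\
C_\kappa h^q&\text{if }\kappa<h<1/\kappa,\\
C(\kappa+\kappa^{p-1}+\eta)h^p&\text{if }h\ge1/\kappa .
\end{cases}
$$
By \eqref{hbounds} and Step 2, $\|\mathcal N(v)-h^p\|_1\le\big(C(\kappa+\kappa^{p-1}+\eta)+C_\kappa\eta^{q-1}\big)F_i$. This is $o(1)F_i$ if we choose first $\kappa$ and then $\eta$ small. Finally, $\int h^p\psi_i\,d\sigma_i$ differs from $\sum_J\Phi_{ij}$ by at most $\int(W_J^p-\Sigma_J)U_i\le\eta F_i$.
\end{proof}

We write $\B_\nu\to\B$ if each index of $\B$ is an index of $\B_\nu$ for large $\nu$, the corresponding centers and scales converge, and the mass of $\B_\nu$ converges to that of $\B$.

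\begin{lemma}\label{Lem:cont}
Let $\B_\nu\to\B$, with each $\B_\nu$ being $\eta$-admissible. Then $\B$ is $\eta$-admissible, $u_\nu\to u$ in $L^p(\N)$, and $c_{i,\nu}\to c_i$ for each index $i$ of $\B$.
\end{lemma}

\begin{proof}
Admissibility follows from Fatou's lemma for finite subfamilies, and then from monotone convergence. Outside a large finite set of indices, the mass of $\B_\nu$ is small for all large $\nu$. So \eqref{Lp} gives $W_\nu\to W$ in $L^p$, and also $\Sigma_\nu\to\Sigma$ in $L^1$.

Solve \eqref{system} by iteration from $0$. All iterates are uniformly bounded. We claim that at each step $\phi_{i,\nu}$ and $g_\nu$ converge locally in measure, as $\nu\to\infty$, to the corresponding iterates for $\B$. If this holds at one step, then $f_\nu\to f$ locally in measure. Hence $\mathcal R_\nu(f_\nu)\to\mathcal R(f)$ in $L^1$, and the potentials of these functions converge in $L^1_{\rm loc}$. This gives the claim for the next $g_\nu$. It holds for the next $\phi_{i,\nu}$ because $\pi_{i,\nu}\to\pi_i$ and $\mathcal A$ is bounded on $L^1(\sigma)$.

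The iterations converge at a rate independent of $\nu$. So the solutions also satisfy $f_\nu\to f$ boundedly and locally in measure, and the lemma follows.
\end{proof}

\subsection{Towers and the Pohozaev flux}
A \emph{tower} at $x_0$ with ratio at most $t$ is a sequence of bubbles $U_0,U_1,\dots$ with
$$
\lambda_{k+1}\le t\lambda_k,\qquad\xi_k=x_0\circ\delta_{\lambda_k}(y_k^{-1}),\qquad y_k=y(\omega_k),\quad|\omega_k|\le\tfrac1{10}.
$$
Then $\pi_k(x_0)=y_k$, $\supp\beta_k\subset B(x_0,C_0\lambda_k)$, and
\begin{equation}\label{size}
U_k(x)\asymp\lambda_k^s\,(\lambda_k+d(x,x_0))^{-2s}.
\end{equation}
The \emph{neck radii} are $r_k=\sqrt{\lambda_k\lambda_{k+1}}$. We will often use the elementary inequality
\begin{equation}\label{split}
(X+Y)^p\le(1+\kappa)X^p+C_\kappa Y^p\qquad(X,Y\ge0,\ \kappa>0).
\end{equation}

\begin{lemma}\label{Lem:tower}
A tower with ratio at most $t$ is $o(1)$-sparse as $t\to0$.
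\end{lemma}

\begin{proof}
A subfamily is again a tower, possibly finite, so it suffices to estimate $G(W^p)$. Let $x_0=0$ and $r_{-1}=\infty$. Put $r_k=0$ if $U_k$ is the last bubble, and omit terms that refer to missing bubbles. On $\{r_k<|x|\le r_{k-1}\}$, \eqref{size} gives
$$
W-U_k\le C(\lambda_{k-1}^{-s}+\lambda_{k+1}^s|x|^{-2s})\le CU_k .
$$
So $(W-U_k)^p\le CV_kU_k$ there, where $V_k=\lambda_{k-1}^{-2}\one_{\{|x|\le r_{k-1}\}}+\lambda_{k+1}^2|x|^{-4}\one_{\{|x|>r_k\}}$. By \eqref{elem}, $GV_k\le Ct$. Now \eqref{split} and Lemma \ref{Lem:ineq}(a) give $G(W^p)\le(1+\kappa+C_\kappa t)W$.
\end{proof}

Let $\mathcal Z$ be the generator of the dilations, and let $\Lambda u=\mathcal Zu+su$. Fix $\chi\in C_c^\infty(B(0,2))$ with $\chi=1$ on $B(0,1)$, and let $\chi_r=\chi\circ\delta_{1/r}$. The \emph{flux} of $u$ about the origin is
$$
\P(u,r)=\int\Lambda u\,\nabla u\cdot\nabla\chi_r-\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)\mathcal Z\chi_r\ dx .
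$$
The flux about any other point is defined by left translation. From $[Z_j,\mathcal Z]=Z_j$ and $\operatorname{div}\mathcal Z=Q$ we get the Pohozaev identity (cf. \cite{GV})
$$
\sum_jZ_j(\Lambda u\,Z_ju)-\operatorname{div}\Big(\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)\mathcal Z\Big)=(\Delta u+u^p)\Lambda u .
$$
Integrating against $\chi_r-\chi_{r'}$, we see that for $r'<r$,
\begin{equation}\label{poh}
\P(u,r)=\P(u,r')\quad\text{if }-\Delta u=u^p\text{ near }\{r'\le|x|\le2r\}.
\end{equation}

\begin{lemma}\label{Lem:neck}
Let $W$ be the sum of a tower at $x_0$ with ratio at most $t$. Suppose that $-\Delta u=u^p$ and $|u-W|\le\kappa\lambda_k^{-s}$ on $\{r_k/4<d(x,x_0)<4r_k\}$. Then, as $t,\kappa\to0$, the flux about $x_0$ satisfies
$$
\P(u,r_k)=sM(\lambda_{k+1}/\lambda_k)^s\,(U(y_k)+o(1)).
$$
\end{lemma}

\begin{proof}
Let $x_0=0$, $t_k=\lambda_{k+1}/\lambda_k$, and $\tilde u=\lambda_k^s\,u\circ\delta_{r_k}$. On $\{\frac14<|x|<4\}$, the bubbles $U_k$ and $U_{k+1}$ contribute $U(y_k)+o(1)$ and $M\Gamma+o(1)$ to $\tilde u$. The others contribute $o(1)$. Since $-\Delta\tilde u=t_k\tilde u^p$, interior estimates give $\tilde u=U(y_k)+M\Gamma+o(1)$ in $C^1(\{1\le|x|\le2\})$.

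Let $\P_0$ be the quadratic part of $\P$. By scaling, $\P(u,r_k)=t_k^s(\P_0(\tilde u,1)+O(t_k))$. The number $\P_0(\Gamma,r)=r^{-2s}\P_0(\Gamma,1)$ does not depend on $r$, by the Pohozaev identity for harmonic functions. So it is zero. For a constant $X$ we therefore have $\P_0(X+M\Gamma,1)=sXM\int\nabla\Gamma\cdot\nabla\chi=sXM$.
\end{proof}

\section{Geometric applications}\label{Sect:geo}

\subsection{Singular Yamabe problems}
In each of the four geometries, the structure $\theta=u^{2/s}\theta_0$ on a domain of $\N$ has length element $u^{1/s}$ and volume $dv_\theta=u^{p+1}dx$, up to constants. Its curvature is given by $-b\Delta u=R_\theta u^p$ for a constant $b>0$ (cf. \cite[Section 4.1]{MQ}). Relative to the standard structure on $\Sp$, its conformal factor is $u/U$.

\begin{theorem}\label{Thm:main}
For a proper closed subset $S\subset\Sp$ with at least two points, the conditions \textup{(a)}, \textup{(b)}, \textup{(c)} and \textup{(d)} of the introduction are equivalent. The implications among \textup{(a)}, \textup{(c)} and \textup{(d)} also hold when $S$ is a single point.
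\end{theorem}

Clearly (b) and (c) each imply (d). Assume (d), with $\Omega$ bounded in $\N$. H\"older's inequality gives $R_\theta^-u^p\in L^1(dx)$, so Theorem \ref{Thm:super} gives (a).

Assume (a), and take $\mu$ as in Theorem \ref{Thm:potential}(iii). Then $G\mu/U$ is the Green potential on $\Sp$ of the measure $U\mu$, which is supported in $S$. So it defines a smooth scalar-flat structure on $\Sp\setminus S$. This structure is complete by Proposition \ref{Prop:curves}(a), and (c) follows.

The rest of the section proves that (a) implies (b).

\subsection{Generations of towers}
We fix a small $\eta>0$, and then $\epsilon>0$ small in terms of $\eta$. Both depend only on $\N$. From now on $o(1)$ denotes quantities that these two choices make uniformly as small as we wish.

We will choose finite sets $A_1,A_2,\dots$, called \emph{generations}, and numbers $\rho_m>0$. Each $a\in A_m$ has a point $x_a\in S$ and a scale $\lambda_a>0$. Let $\mu^m$ be the measure with mass $\lambda_a^s$ at $x_a$ for $a\in A_m$. For $a\in A_m$ we will have
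\begin{equation}\label{gen}
d(x_a,x_b)\ge\rho_m\ \text{ for all }b\ne a\text{ in }A_1\cup\dots\cup A_m,\qquad\V_{\rho_m}\mu^m(x_a)\le\epsilon .
\end{equation}
By \eqref{trunc}, this implies $G_{\rho_m}\mu^m(x_a)\le(\epsilon/\rho_m)^s$ and $\lambda_a\le\epsilon\rho_m$.

\subsubsection{Parameters}
Let $\mathcal D=[\frac12,2]\times\{|\omega|\le\frac1{10}\}\subset\R\times\R^N$. Let $\K_m$ be the product of copies of $\mathcal D$ indexed by the pairs $(a,k)$ with $a\in A_1\cup\dots\cup A_m$ and $k\ge0$. It is compact and convex.

A point $P=(\tau_{a,k},\omega_{a,k})\in\K_m$ determines a family $\B_m(P)$, with one tower at each $x_a$, by induction on $m$. Let $W_m$ and $\Sigma_m$ denote its sums, with $W_0=0$. For $a\in A_m$ put
\begin{equation}\label{Ea}
E_a=M\lambda_a^s\Big(W_{m-1}(x_a)+\sum_{b\in A_m\setminus\{a\}}M\lambda_b^s\,\Gamma(x_a,x_b)\Big).
\end{equation}
The tower at $x_a$ is then defined by
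\begin{equation}\label{scales}
y_{a,k}=y(\omega_{a,k}),\qquad\lambda_{a,0}=\lambda_a,\qquad M\Big(\frac{\lambda_{a,k+1}}{\lambda_{a,k}}\Big)^sU(y_{a,k})=\tau_{a,k}E_a .
\end{equation}
We also set $\tau_{a,-1}=1$. We require the following for all $P\in\K_m$.
\begin{itemize}
\item[(R1)] $M\lambda_a^sW_{m-1}(x_a)\le\epsilon^{2s}$ for $a\in A_m$.
\item[(R2)] $\B_m(P)$ is $(1-2^{-m})\eta$-sparse.
\item[(R3)] If $i$ is a bubble in a tower $a$ of a generation before $m$, then the sum of $F_{ij}$ over the bubbles $j$ of generation $m$ is at most $2^{-m}\eta E_a$.
\item[(R4)] If $m\ge2$, then $\mu^m(S)\le2^{-m}$, and $\int_0^{1/m}(G_r\Sigma_m(x))^{1/s}dr\ge c\epsilon$ for all $x\in S$.
\end{itemize}
A fifth requirement is stated in Section \ref{Sub:balance}.

By \eqref{gen} and (R1), $E_a\le C\epsilon^{2s}$. So all towers have ratio at most $C\epsilon^2$. In particular $\lambda_{a,k}\le2^{-k}\lambda_a$ and $\sum_k\lambda_{a,k}^s\le2\lambda_a^s$. It follows that $E_a$ is continuous in $P$, and that $\B_m(P)$ is continuous in $P$ in the sense of Lemma \ref{Lem:cont}.

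\subsubsection{Choice of the generations}
The first generation consists of two distinct points of $S$. We let $\rho_1$ be their distance and give both the scale $2^{-1/s}\epsilon\rho_1$. Then \eqref{gen} holds. Since there are two points, $E_a>0$ for $a\in A_1$. For later generations $E_a>0$ because $W_{m-1}>0$.

Let $m\ge2$, and call the towers of earlier generations \emph{old}. Choose $k_1$ with $2^{1-k_1}\lambda_a\le1/m$ for all old $a$. Choose $\ell>0$ smaller than all distances between old points, and smaller than $\min_{\K_{m-1}}\lambda_{a,k_1}$ for all old $a$. The compact set
$$
K=S\setminus\bigcup_{a\text{ old}}B(x_a,\ell)
$$
has capacity zero. If $K$ is empty, let $A_m=\emptyset$. Otherwise let $\mu^m=\epsilon^s\mu_\rho$, where $\mu_\rho$ is given by Lemma \ref{Lem:equil} for $K$, and $\rho=\rho_m\le\ell$ is to be chosen small. Then \eqref{gen} holds, and $\mu^m(S)\to0$ as $\rho\to0$.

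\begin{lemma}\label{Lem:sparse}
The requirements \textup{(R1)--(R4)} hold for $m=1$. If they hold for the earlier generations, then they hold for generation $m$ whenever $\rho$ is small enough.
\end{lemma}

\begin{proof}
By \eqref{size}, $W_{m-1}$ is bounded on $K$ uniformly in $P$. Since $\lambda_a\le\epsilon\rho$, (R1) follows.

Next we show that a single generation is $\frac\eta2$-sparse, which includes (R2) for $m=1$. Let $J$ be a subfamily of it, and let $W_{a,J}$ be the part of $W_J$ in tower $a$. Let $\mu_J\le2\mu^m$ be the measure that puts the mass of this part at $x_a$. A point $x$ lies within distance less than $\rho_m/2$ of at most one $x_a$. By \eqref{size}, the remaining towers contribute at most $CG_{\rho_m}\mu_J(x)$ to $W_J(x)$, and $G_{\rho_m}\mu_J\le CW_J$. By \eqref{split},
$$
W_J^p\le(1+\kappa)\sum_aW_{a,J}^p+C_\kappa(G_{\rho_m}\mu_J)^p .
$$
Lemmas \ref{Lem:tower} and \ref{Lem:ineq}(b) now give $G(W_J^p)\le(1+\frac\eta2)W_J$, if we take first $\kappa$ and then $\epsilon$ small in terms of $\eta$.

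For $m\ge2$, let $X=W_{m-1}$ and $Y=W_m-W_{m-1}$, and let $V=\min\{X,Y\}^{p-1}$. For the corresponding parts of any subfamily, \eqref{split} gives
$$
(X_J+Y_J)^p\le(1+\kappa)(X_J^p+Y_J^p)+C_\kappa VY_J .
$$
On the old balls $B(x_a,\ell/2)$ we have $Y\le C\ell^{-2s}\mu^m(S)$. Outside them $X\le C'(1+|x|)^{-2s}$. Here and in the next sentence $C'$ is independent of $\rho$ and $P$. Thus $V\le C'(1+|x|)^{-4}$. Also $Y\to0$ in $L^1_{\rm loc}$ as $\rho\to0$, so $V\to0$ in $L^Q$. Using H\"older's inequality on a large ball and \eqref{elem} outside it, we find $\|GV\|_\infty\to0$ uniformly in $P$. By Lemma \ref{Lem:ineq}(a), (R2) holds if first $\kappa$ and then $\rho$ are small.

By Lemma \ref{Lem:two}, the sum in (R3) is at most $C\lambda_a^sY(x_a)\le C\lambda_a^s\ell^{-2s}\mu^m(S)$. Since $\min_{\K_{m-1}}E_a>0$, (R3) holds for small $\rho$.

For (R4), note that a bubble $j$ in tower $a$ satisfies $G_r(U_j^p)(x)\ge c\lambda_j^s\max\{r,d(x,x_a)\}^{-2s}$ for $r\ge\lambda_j$. If $d(x,x_a)<\ell$ for an old $a$, then the bubble $(a,k_1)$ contributes at least $c$ to the integral over $\lambda_{a,k_1}<r<2\lambda_{a,k_1}$. If $x\in K$, then $G_r\Sigma_m(x)\ge c\,G_r\mu^m(x)$ for $r\ge\rho$, and for small $\rho$,
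$$
\int_\rho^{1/m}(G_r\mu^m(x))^{1/s}dr\ge\frac\epsilon4-m\,\mu^m(S)^{1/s}\ge\frac\epsilon8 .\qedhere
$$
\end{proof}

\subsection{Balancing}\label{Sub:balance}

\begin{lemma}\label{Lem:force}
Assume \textup{(R1)--(R3)} for the first $m$ generations. Then every $\B_m(P)$ is $\eta$-admissible. For $i=(a,k)$, the vector $b_i=-c_i/E_a$ satisfies
\begin{equation}\label{bi}
\Big|b_i-\tau_{a,k}\big(\sqrt{1-|\omega_{a,k}|^2},\,\omega_{a,k}\big)+\tau_{a,k-1}e_0\Big|\le\frac1{100}.
\end{equation}
\end{lemma}

\begin{proof}
We sort the bubbles $j\ne i$ into five groups.

(1) Let $j=(a,k+1)$. The image under $\pi_i$ of the probability measure $U_j^p\,dx/(M\lambda_j^s)$ concentrates at $y_{a,k}$, and $U\psi$ is bounded and continuous. By \eqref{scales}, $\Phi_{ij}=E_a(\tau_{a,k}\psi(y_{a,k})+o(1))$.

(2) Let $k\ge1$ and $j=(a,k-1)$. Lemma \ref{Lem:two} with $x_0=x_a$, together with \eqref{scales}, gives $\Phi_{ij}=E_a(-\tau_{a,k-1}e_0+o(1))$.

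(3) For $j=(a,l)$ with $|l-k|\ge2$, Lemma \ref{Lem:two} gives $F_{ij}\le(CE_a)^{|l-k|}$. These terms sum to $O(E_a^2)$.

(4) Let $J$ consist of the other towers of the same generation $m'$ as $a$, and of all earlier towers. By \eqref{Ea} and the bound $\lambda_b\le\epsilon\,d(x_a,x_b)$ for $b\in A_{m'}\setminus\{a\}$, we have $M\lambda_a^sW_J(x_a)=(1+o(1))E_a$. For $j\in J$ the number $D$ in Lemma \ref{Lem:two} is at least $c\rho_{m'}\ge c\lambda_a/\epsilon$. So $\sum_J\Phi_{ij}=E_a(-e_0+o(1))$ if $k=0$. If $k\ge1$, then $\sum_JF_{ij}\le C(\lambda_{a,k}/\lambda_a)^sE_a\le CE_a^2$.

(5) By (R3), later generations contribute at most $\eta E_a$ to $F_i$.

By Lemma \ref{Lem:two}, each group contributes at most $CE_a$ to $F_i$. Hence $F_i\le C\epsilon^{2s}\le\eta$, and \eqref{bi} follows from \eqref{force}.
\end{proof}

We call $P=(P_i)\in\K_m$ an \emph{equilibrium} if
$$
b_i(P)\cdot(P'-P_i)\ge0\qquad\text{for all }i\text{ and all }P'\in\mathcal D .
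$$
Equivalently, $P$ is fixed by the map that replaces each $P_i$ by the point of $\mathcal D$ nearest to $P_i-b_i(P)$. This map is continuous by Lemma \ref{Lem:cont}. So equilibria exist by the Schauder--Tychonoff theorem. If $P_i$ is interior to $\mathcal D$ at an equilibrium, then $c_i=0$.

At any equilibrium,
\begin{equation}\label{step}
|\tau_{a,k-1}-1|\le0.3\quad\Longrightarrow\quad P_{a,k}\text{ is interior and }|\tau_{a,k}-\tau_{a,k-1}|\le0.03 .
\end{equation}
To see this, write $b_{a,k}=(b^0,b')$ and $P_{a,k}=(\tau,\omega)$, and use \eqref{bi}. If $|\omega|=\frac1{10}$, then $b'\cdot\omega\ge\frac1{200}-\frac1{1000}>0$. If $\tau=2$, then $b^0>0$. If $\tau=\frac12$, then $b^0<0$. Each case contradicts the definition of an equilibrium. Hence $P_{a,k}$ is interior and $b_{a,k}=0$, and \eqref{bi} gives the last inequality.

The errors in \eqref{step} could accumulate along a tower. The flux prevents this. The function $u$ associated with $\B_m(P)$ is smooth away from the finitely many points $x_a$. Let $\P_a(u,r)$ be its flux about $x_a$, and let $r_{a,k}$ be the neck radii. Suppose that on $\{r_{a,k}/4<d(x,x_a)<4r_{a,k}\}$ the equation $-\Delta u=u^p$ holds and the other towers sum to at most $\eta\lambda_{a,k}^{-s}$. Then Lemma \ref{Lem:neck}, with $\kappa=C\eta$, and \eqref{scales} give
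\begin{equation}\label{flux}
\Big|\frac{\P_a(u,r_{a,k})}{sE_a}-\tau_{a,k}\Big|\le\frac1{100}.
\end{equation}
If all $c_i$ vanish, then by \eqref{poh} $\P_a(u,r)$ has a constant value $\P_a(u)$ for small $r$. Our last requirement is the following.
\begin{itemize}
\item[(R5)] At every equilibrium in $\K_m$, all $P_i$ are interior, and $\big|\frac{\P_a(u)}{sE_a}-1\big|<\frac14$ for all $a$.
\end{itemize}

\begin{lemma}\label{Lem:balance}
The requirement \textup{(R5)} holds for $m=1$. If \textup{(R1)--(R5)} hold for the earlier generations, then \textup{(R5)} holds for generation $m$ whenever $\rho$ is small enough.
\end{lemma}

\begin{proof}
\emph{Step 1: the new towers.} Consider an equilibrium in $\K_m$ at which $c_j=0$ for all old bubbles $j$. This condition is vacuous for $m=1$. Let $a\in A_m$. The ball $B(x_a,\rho_m/2)$ does not meet $\supp\beta_j$ for any bubble $j$ of another new tower. On this ball the other towers sum to at most $CE_a\lambda_a^{-s}\le\eta\lambda_a^{-s}$, by \eqref{gen} and \eqref{size}.

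Since $\tau_{a,-1}=1$, \eqref{step} shows that $P_{a,0}$ is interior and $|\tau_{a,0}-1|\le0.03$. Suppose that $P_{a,0},\dots,P_{a,k}$ are interior. The remaining terms $c_{a,l}\cdot\beta_{a,l}$ are supported in $B(x_a,C_0\lambda_{a,k+1})\subset B(x_a,r_{a,k}/4)$. Hence $-\Delta u=u^p$ on $\{r_{a,k}/4<d(x,x_a)<\rho_m/2\}$. By \eqref{poh} and \eqref{flux}, $|\tau_{a,k}-\tau_{a,0}|\le0.02$. So $P_{a,k+1}$ is interior by \eqref{step}. By induction the whole tower is interior, and $|\P_a(u)/(sE_a)-1|\le0.04$. This settles $m=1$.

\emph{Step 2: the old towers.} Let $m\ge2$; we may assume $K\ne\emptyset$. For small $\rho$, the supports of the new $\beta_j$ avoid the old balls $B(x_a,\ell/2)$. On each such ball the other towers, old and new, have a sum that is bounded independently of $\rho$ and $P$. So we can fix $k_0$, independent of $\rho$ and $P$, with the following property. For all old $a$ and $k\ge k_0$, we have $(C_0+4)\lambda_{a,k}<\ell/2$, and that sum is at most $\eta\lambda_{a,k}^{-s}$.

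Suppose that (R5) fails at equilibria $P^\nu$ along a sequence $\rho\to0$. After passing to a subsequence, the old components of $P^\nu$ converge to some $P\in\K_{m-1}$. The new mass tends to zero, so the families converge to $\B_{m-1}(P)$. By Lemma \ref{Lem:cont}, $P$ is an equilibrium and $u_\nu\to u$ in $L^p$. By (R5) for $m-1$, the components $P^\nu_{a,k}$ with $a$ old and $k\le k_0$ are interior for large $\nu$.

Fix an old $a$. It follows that $-\Delta u_\nu=u_\nu^p$ on $\{r^\nu_{a,k_0}/4<d(x,x_a)<\ell/2\}$. There the $u_\nu$ are uniformly bounded above and below, so they converge to $u$ locally in $C^1$. Hence $\P_a(u_\nu,r^\nu_{a,k_0})\to\P_a(u)$, and for large $\nu$,
$$
\Big|\frac{\P_a(u_\nu,r^\nu_{a,k_0})}{sE_a(P^\nu)}-1\Big|<\frac14 .
$$
Fix such a $\nu$. Suppose that $k\ge k_0$ and that $P^\nu_{a,0},\dots,P^\nu_{a,k}$ are interior. Then the equation holds on $\{r^\nu_{a,k}/4<d(x,x_a)<\ell/2\}$. By \eqref{poh} and \eqref{flux}, $|\tau^\nu_{a,k}-1|\le0.26$. So $P^\nu_{a,k+1}$ is interior by \eqref{step}.

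Thus, for large $\nu$, all old components of $P^\nu$ are interior, and the old fluxes satisfy the bound in (R5). Step 1 then shows that (R5) holds at $P^\nu$, which is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of \textup{(a)}$\Rightarrow$\textup{(b)} in Theorem \ref{Thm:main}]
By Lemmas \ref{Lem:sparse} and \ref{Lem:balance}, we can choose all generations so that (R1)--(R5) hold. For each $m$ take an equilibrium $P^m\in\K_m$. By (R5), all its vectors $c_i$ vanish.

Along a subsequence, every component of $P^m$ converges. Generation $m\ge2$ has mass at most $2^{1-m}$. So the families $\B_m(P^m)$ converge to a family $\B$, whose first $m$ generations form a family $\B_m(P)$ with $P\in\K_m$, for every $m$. By Lemma \ref{Lem:cont}, the function $u$ associated with $\B$ satisfies
$$
u=G(u^p),\qquad\tfrac12W\le u\le2W,\qquad W=G\Sigma .
$$
By \eqref{size}, $W$ is continuous on $\N\setminus S$ and comparable to $U$ near infinity. Thus $v=u/U$ satisfies $v=T(v^p)$ on $\Sp$, and it is locally bounded above and away from zero on $\Sp\setminus S$. So $v$ is smooth there, including at the pole. It defines a conformal structure of constant positive scalar curvature on $\Sp\setminus S$.

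Finally, let $x\in S$. By (R4), $\int_0^{1/m}(G_r\Sigma(x))^{1/s}dr\ge c\epsilon$ for every $m\ge2$. Hence $\V_0\Sigma(x)=\infty$, and $\W\Sigma(x)=\infty$ by Lemma \ref{Lem:equiv}. Since $u\ge\frac12G\Sigma$, Proposition \ref{Prop:curves}(a) shows that every horizontal curve in $\Sp\setminus S$ that accumulates on $S$ has infinite length. The structure is therefore complete.
\end{proof}

\end{document}
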